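\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
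\newcommand{\PU}{\mathrm{PU}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The density hypothesis in unbounded degree]
{The density hypothesis for congruence lattices over number fields of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\PGL_2(\bbR)^a\times\PGL_2(\bbC)^b$ be a cocompact congruence
lattice. We prove the Sarnak--Xue density bound for $\Gamma$, simultaneously in
the volume and in all spectral parameters, with no $\epsilon$ in the exponent and
with a constant depending only on $a$ and $b$. The only hypothesis is a condition
on the level, which is empty once the trace field has degree at least $a+2b+2$.
This removes the restriction to bounded degree from a theorem of Fr\k{a}czyk,
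Harcos, Maga and Mili\'cevi\'c. As applications, we determine up to an additive
constant the typical distance on the corresponding surfaces and three-manifolds,
and the number of $\mathsf T$ gates needed to approximate a typical element of
$\PU(2)$.
\end{abstract}
\maketitle

\section*{Introduction}
Selberg's eigenvalue conjecture predicts that a congruence hyperbolic surface has
no Laplace eigenvalue in $(0,\frac14)$. For many purposes it is enough to know
that such eigenvalues are rare. Let $m(\pi,\Gamma)$ be the multiplicity of an
irreducible unitary representation $\pi$ in $L^2(\Gamma\bs G)$, and let $p(\pi)$
be the infimum of the $p\geq2$ for which $\pi$ has a nonzero matrix coefficient in
$L^p(G)$. In \cite{SX}, Sarnak and Xue conjectured that
\begin{equation}\label{e:SX}
m(\pi,\Gamma)\ll_\epsilon\vol(\Gamma\bs G)^{2/p(\pi)+\epsilon}
\end{equation}
for the principal congruence subgroups of a fixed cocompact arithmetic lattice,
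and proved this for $\SL_2(\bbR)$ and $\SL_2(\bbC)$. The same bound for the total
multiplicity of a bounded set of representations is called the density
hypothesis. We refer to \cite{HK,Hum} for further results on these two groups,
and to \cite{ABN,Lut} for recent work on other groups.

It is natural to let the commensurability class vary as well. In \cite{FHMM},
Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c proved the spherical density
hypothesis for $\SL_2(\bbR)^a\times\SL_2(\bbC)^b$, uniformly over the standard
congruence groups, of level prime to the discriminant, in all division quaternion
algebras over all number fields of bounded degree. Their proof counts conjugacy
classes by the geometry of numbers, and they point out that the dependence on the
degree seems difficult to remove \cite[\S1.3]{FHMM}. Without a bound on the
degree, limit multiplicities and Benjamini--Schramm convergence are known from
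the work of Fr\k{a}czyk \cite{Fra} and of Fr\k{a}czyk, Hurtado and Raimbault
\cite{FHR}, but these results do not reach the exponent in \eqref{e:SX}.

In this paper we remove the dependence on the degree. The argument also removes
the $\epsilon$, and it applies to non-spherical representations and to congruence
groups of any shape.

We first fix some terminology (see section \ref{s:background} for details). Let
$G=\PGL_2(\bbR)^a\times\PGL_2(\bbC)^b$ with $a+b\geq1$. Let $F$ be a number field
with $b$ complex places, and $B$ a division quaternion algebra over $F$ that
splits at exactly $a$ real places. A lattice $\Gamma\subset B^\times/F^\times$ in
$G$ is a congruence lattice of level $\fn$ if it contains the image of
$\{x\in\calO^1:x\equiv1\bmod\fn\calO\}$, where $\calO^1$ is the norm one group of
a maximal order. We call it \emph{admissible} if $\fn$ can be chosen so that two
of the ramified places of $B$ do not divide it. Real places never divide $\fn$,
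and $B$ ramifies at two places at least. Hence a congruence lattice is admissible
in each of the following cases:
\begin{itemize}
\item $[F:\bbQ]\geq a+2b+2$, with no condition on the level;
\item the level is prime to the discriminant of $B$.
\end{itemize}
The second case includes the images in $G$ of all the lattices of \cite{FHMM}.
Throughout, $V=\vol(\Gamma\bs G)$.

\subsection*{Density of the exceptional spectrum}
We cover the unitary dual of each factor of $G$ by pieces of unit size, one of
which contains all the non-tempered representations (see section
\ref{s:cells}). A product of such pieces is called a \emph{cell}. Every bounded
subset of $\widehat G$ is covered by finitely many cells. Let $\mu$ be the
Plancherel measure.

\begin{thm}\label{t:density}
There is a constant $C$, depending only on $a$ and $b$, such that for every
admissible lattice $\Gamma\subset G$, every cell $A\subset\widehat G$ and every
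$p\geq2$,
\[
\sum_{\pi\in A,\ p(\pi)\geq p}m(\pi,\Gamma)\leq C\,\big(V\mu(A)\big)^{2/p}.
\]
\end{thm}

For example, let $\calM$ be an admissible hyperbolic surface, such as any compact
congruence surface whose trace field has degree at least three. Then for
$0<t\leq\frac12$ the number of its eigenvalues in $[0,\frac14-t^2]$ is at most
$C\vol(\calM)^{1-2t}$, with $C$ absolute. For an admissible three-manifold and
$0<t\leq1$, the number of eigenvalues in $[0,1-t^2]$ is at most
$C\vol(\calM)^{1-t}$.

\begin{rem}
Torsion is allowed, and no lower bound on the systole is needed. The theorem does
not cover non-cocompact lattices, nor the inadmissible levels in degree at most
$a+2b+1$. Both exceptions concern fields of bounded degree only.
\end{rem}

\subsection*{Counting lattice points}
Theorem \ref{t:density} has a geometric counterpart. For a Borel set $E\subset G$
of finite measure and $x,y\in\Gamma\bs G$, put
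$N_E(x,y)=\#(\Gamma\cap xEy^{-1})$. Its mean value is $\lambda=\vol(E)/V$. A
Poisson variable with this mean has second moment $\lambda+\lambda^2$.

\begin{thm}\label{t:moment}
There is a constant $C$, depending only on $G$, such that for every admissible
lattice $\Gamma\subset G$ and every Borel set $E$ of finite measure,
\[
\frac1{V^2}\int_{\Gamma\bs G}\int_{\Gamma\bs G}N_E(x,y)^2\,dx\,dy
\leq C(\lambda+\lambda^2).
\]
\end{thm}

For a ball, this gives the lattice point bound of Sarnak and Xue on average over
the center, with no $\epsilon$ (Corollary \ref{c:count}). We prove Theorem
\ref{t:moment} in a setting where $G$ may also have $p$-adic and compact factors.

\subsection*{Typical distances and golden gates}
Since nothing is lost in Theorem \ref{t:moment} beyond a constant, it leads to
covering results that are sharp up to an additive constant.

\begin{thm}\label{t:distance}
There are absolute constants $C,\kappa>0$ with the following property. Let
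$\calM=\Gamma\bs\bbH^{d+1}$, where $d\in\{1,2\}$ and $\Gamma$ is admissible, and
let $x,y$ be independent uniformly distributed points of $\calM$. Then for all
$u\geq0$,
\[
\mathrm{Prob}\Big(\big|\dist(x,y)-\tfrac1d\log\vol(\calM)\big|>u\Big)
\leq Ce^{-\kappa u}.
\]
\end{thm}

\begin{rem}
For principal congruence covers of a fixed arithmetic surface, Golubev and Kamber
\cite{GK} obtained a window of size $o(\log\vol(\calM))$. They obtained
$O(\log\log\vol(\calM))$ under Selberg's conjecture, and asked for an
unconditional proof. In a normal cover of a fixed compact surface, the deck group
moves any point to within bounded distance of any other. So Theorem
\ref{t:distance} gives a bounded window, for every base point, when the surface is
compact and the level is prime to the discriminant. We do not treat
$\SL_2(\bbZ)$, which their question also includes.
\end{rem}

Next let $B$ be a totally definite quaternion algebra, split at a prime $\fp$. Let
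$\Gamma\subset\PGL_2(F_\fp)\times\PU(2)$ be a congruence lattice acting
transitively on the vertices of the tree of $\PGL_2(F_\fp)$. Fix a vertex $o$, and
regard $\Gamma_n=\{\gamma\in\Gamma:\dist(o,\gamma o)\leq n\}$ as a subset of
$\PU(2)$. These are the golden gate circuits of \cite{Sar,PS}. The basic example
is the Clifford+$\mathsf T$ group, for which $F=\bbQ(\sqrt2)$ and $\Gamma_n$
consists of the elements of $\mathsf T$-count at most $n$. Admissibility
(Definition \ref{d:adm}) is automatic when $F\neq\bbQ$.

\begin{thm}\label{t:gates}
For $\Gamma$ as above and admissible, there are $C,\kappa>0$ such that for all
$n\geq0$ and $0<\omega\leq1$, the balls of Haar measure $\omega$ centered at the
points of $\Gamma_n$ cover $\PU(2)$ outside a set of measure at most
$C(\omega|\Gamma_n|)^{-\kappa}$.
\end{thm}

Thus the balls almost cover as soon as $\omega|\Gamma_n|\to\infty$, which is the
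threshold for randomly placed balls. Parzanchevski and Sarnak \cite{PS} proved
this with an extra factor $(\log|\Gamma_n|)^2$, using the Ramanujan conjecture. In
particular, outside a set of measure $\delta$, every element of $\PU(2)$ is within
$\epsilon$ of a Clifford+$\mathsf T$ circuit of $\mathsf T$-count at most
$3\log_2(1/\epsilon)+O_\delta(1)$. Comparing volumes shows that this is optimal up
to the bounded term.

\subsection*{The sign of the geometric side}
The proof does not estimate any class number or count any conjugacy classes. A
test function that isolates a discrete series representation at one place changes
the sign of the elliptic terms in the trace formula. This is visible in the
Eichler--Selberg formula, and in the factor $(-1)^n$ of the hybrid trace formula
in \cite[\S2.3]{Kel}. The forms on $B$ are in the discrete series at an even
number of places. We drop the condition at one of them, which enlarges the family
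by a bounded factor. All the non-identity terms then become negative and can be
discarded.

For holomorphic forms of weight two, the resulting inequality says that a Hecke
correspondence has a nonnegative number of fixed points. Positivity of this kind
underlies the bounds of Ihara \cite{Iha} and of Drinfeld and Vl\u{a}du\c{t}
\cite{DV} for curves over finite fields.

\subsection*{Outline of paper}
Section \ref{s:background} describes admissible lattices adelically and lists the
facts we use about automorphic forms. In section \ref{s:trace} we set up the trace
formula for an auxiliary quaternion algebra and determine the sign of its
geometric side. Section \ref{s:main} contains the main estimate and the proof of
Theorem \ref{t:moment}. We prove Theorem \ref{t:density} in section
\ref{s:density}, and Theorems \ref{t:distance} and \ref{t:gates} in section
\ref{s:applications}.

\section{Background}\label{s:background}
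\subsection{Congruence lattices}
Let $F$ be a number field with adele ring $\bbA$, and let $B$ be a division
quaternion algebra over $F$, with reduced norm $\nu$ and norm one group $B^1$. Put
$G_v=B_v^\times/F_v^\times$. This group is compact if $v$ is ramified in $B$, and
is $\PGL_2(F_v)$ otherwise. For a finite set of places $T$, a subscript $T$
denotes the product over $T$, and $\bbA^T$ denotes the adeles outside $T$.

Let $S$ be a finite set of places that contains all the split archimedean places,
at least one split place, and no finite ramified place. Put $G=\prod_{v\in S}G_v$.

\begin{defn}\label{d:adm}
A subgroup $\Gamma\subset B^\times/F^\times$ is an admissible lattice in $G$ if
there are distinct ramified places $v_0,v_1$ with $v_0\notin S$, and a compact
open subgroup $W\subset B^1(\bbA^T)$, where
\[
T=S\cup\{v\mid\infty\}\cup\{v_0,v_1\},
\]
such that $\Gamma$ contains the image of $B^1\cap W$ with finite index.
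\end{defn}

All the places in $T\setminus S$ are ramified, so $\Gamma$ is indeed a cocompact
lattice in $G$. When $S$ is the set of split archimedean places we recover the
definition in the introduction, since a maximal order contains $B_v^1$ at every
finite ramified place. We fix $\Gamma,v_0,v_1,T$ and write $\tilde\Gamma$ for the
preimage of $\Gamma$ in $B^\times$.

\begin{lem}\label{l:adelic}
There are a compact open subgroup $U\subset(\bbA^T)^\times$ and an open subgroup
$K\subset B^\times(\bbA^T)$ containing $F^\times U$, such that $K/F^\times U$ is
compact and $B^\times\cap K=\tilde\Gamma$.
\end{lem}
\begin{proof}
Choose a compact open subgroup $J_0\subset B^\times(\bbA^T)$ with
$J_0\cap B^1(\bbA^T)\subset W$. The group $\calE=F^\times\cap J_0$ has finite
index in the $T$-units, and so does its subgroup of squares $\calE^2$. By
Chevalley's theorem \cite{Che}, every subgroup of finite index in the $T$-units is
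a congruence subgroup. So there is a compact open subgroup
$U_0\subset(\bbA^T)^\times$ with $F^\times\cap U_0\subset\calE^2$.

Put $J_1=J_0\cap\nu^{-1}(U_0)$. If $x\in B^\times\cap J_1$, then $\nu(x)=e^2$ with
$e\in\calE$, and $x/e\in B^1\cap W$. Hence $B^\times\cap J_1\subset\tilde\Gamma$.
The image of $B^1\cap J_1$ has finite index in $\Gamma$, so $J_1$ has finitely many
$\Gamma$-conjugates. Their intersection $J$ is compact, open and normalized by
$\tilde\Gamma$. Take $K=\tilde\Gamma J$ and $U=J\cap(\bbA^T)^\times$. Then
$B^\times\cap K=\tilde\Gamma(B^\times\cap J)=\tilde\Gamma$, and $F^\times J$ has
finite index in $K$.
\end{proof}

\subsection{Quotients}
The group $Z=F_T^\times\times F^\times U$ is open and of finite index in
$\bbA^\times$. Put
\[
\calG=B^\times(\bbA)/Z=\prod_{v\in T}G_v\times B^\times(\bbA^T)/F^\times U.
\]
We give measure one to $K/F^\times U$ and to each compact factor $G_v$, $v\in T$.
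This is harmless, as our estimates do not depend on the normalization of the Haar
measure of $G$. Let
\[
Y=B^\times\bs\calG\Big/\Big(\prod_{v\in T\setminus S}G_v\times K\Big),
\qquad
\calC=\bbA^\times/F^\times\nu(B_T^\times K),\qquad h=|\calC|.
\]
By strong approximation for $B^1$ and the norm theorem \cite[Chapter III]{Vig},
the map $\nu:Y\to\calC$ is onto and its fibers are the $G$-orbits. By Lemma
\ref{l:adelic}, the fiber over $1$ is $\Gamma\bs G$. Every nontrivial character of
$\calC$ has integral zero over $Y$, so all fibers have the same volume. Thus
\begin{equation}\label{e:volume}
\vol(B^\times\bs\calG)=hV.
\end{equation}

\subsection{Automorphic representations}\label{s:automorphic}
Let $B'$ be the quaternion algebra that splits at $v_0$ and $v_1$ and agrees with
$B$ at all other places. It may be the matrix algebra. Define
$\calG'=B'^\times(\bbA)/Z$. It is obtained from $\calG$ by replacing $G_{v_i}$ with
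$G'_{v_i}=\PGL_2(F_{v_i})$ for $i=0,1$. We transfer the Haar measure from
$G_{v_i}$ to its inner form $G'_{v_i}$ by means of invariant differential forms.
Equivalently, the Steinberg representation of $G'_{v_i}$ has formal degree one
\cite[\S15]{JL}. At a real place, the Steinberg representation means the discrete
series of weight two.

We use the following standard facts.
\begin{enumerate}
\item[(A)] The adjoint groups of $B^\times$ and $B'^\times$ both have Tamagawa
number two. Hence $\vol(B'^\times\bs\calG')=\vol(B^\times\bs\calG)=hV$.
\item[(B)] The discrete spectra of $B^\times\bs\calG$ and $B'^\times\bs\calG'$ are
multiplicity free. Each consists of characters $\chi\circ\nu$, with $\chi$ an
idele class character, and of further representations, which we call cuspidal.
Cuspidal representations are infinite dimensional at every split place. The
Jacquet--Langlands correspondence \cite{JL} is an injection $\pi\mapsto\pi'$ from
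the cuspidal representations of $\calG$ to those of $\calG'$. It is the local
correspondence at $v_0$ and $v_1$, and the identity at all other places.
\item[(C)] For cuspidal $\pi$, at most four idele class characters $\chi$ satisfy
$\pi\otimes(\chi\circ\nu)\cong\pi$. For $\GL_2$ this is in \cite{LL}, and it passes
to $B$ through the Jacquet--Langlands correspondence.
\end{enumerate}

\subsection{Test functions}
A test function on $G$ is a smooth compactly supported function that is finite on
both sides under a fixed maximal compact subgroup. We call $\gamma\in G$ regular if
each of its components has distinct eigenvalues, and we write $O_\gamma(\phi)$ for
the orbital integral. Along an elliptic component we integrate over the whole
group. Otherwise the positive normalizing constant will not matter.

\begin{defn}
A test function $\phi$ is \emph{doubly positive} if $O_\gamma(\phi)\geq0$ for every
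regular $\gamma\in G$ and $\tr\pi(\phi)\geq0$ for every $\pi\in\widehat G$.
\end{defn}

If $\psi\geq0$ is a test function and $\psi^*(g)=\psi(g^{-1})$, then $\psi*\psi^*$
is doubly positive. A tensor product of doubly positive functions is doubly
positive. By Weyl's integration formula, a doubly positive $\phi$ satisfies
\begin{equation}\label{e:char}
\Big|\int_G\phi\,\xi\Big|\leq\int_G\phi
\qquad\text{for every character }\xi:G\to\{\pm1\}.
\end{equation}
We denote by $c(G)$ the number of these characters. For
$G=\PGL_2(\bbR)^a\times\PGL_2(\bbC)^b$ it is $2^a$.

Nonnegative test functions are dense in the cone of nonnegative functions in
$L^1(G)\cap L^2(G)$. Indeed, by the Peter--Weyl theorem the maximal compact
subgroup has an approximate identity consisting of functions $|u|^2$, with $u$ a
finite sum of matrix coefficients. We convolve a smooth nonnegative function with
these on both sides.

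\section{Trace formula}\label{s:trace}
\subsection{The function at $v_1$}
Put $H=G_{v_1}$ and $H'=G'_{v_1}$. If $v_1$ is finite, $\rho$ will denote the
trivial representation of $H$, and $\rho'$ the Steinberg representation of $H'$. If
$v_1$ is real, $\rho$ will denote any of the irreducible representations $\rho_m$,
$m\geq1$, of $H=\PU(2)$. The character of $\rho_m$ at a rotation by $\theta$ is
\[
\chi_{\rho_m}(\theta)=\frac{\sin((m-\frac12)\theta)}{\sin(\theta/2)},
\]
and $\rho_m'$ is the discrete series $D_{2m}$ of weight $2m$. In both cases $\rho'$
is the local Jacquet--Langlands transfer of $\rho$. It has a pseudo-coefficient,
that is, a test function $f_\rho$ on $H'$ with the following properties.
\begin{enumerate}
\item[(P1)] The trace of $f_\rho$ is $1$ on $\rho'$, and $0$ on every other
infinite dimensional irreducible unitary representation. On a character
$\chi\circ\det$ it is $-1$ if $\rho=\chi\circ\nu$, and $0$ otherwise.
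\item[(P2)] $f_\rho(1)=\dim\rho$.
\item[(P3)] $O_\gamma(f_\rho)=0$ for split regular $\gamma$. For elliptic regular
$\gamma$ we have $O_\gamma(f_\rho)=-\chi_\rho(\eta)$, where $\eta\in H$ has the same
ratio of eigenvalues as $\gamma$.
\end{enumerate}
At a finite place, $f_\rho$ is minus the Euler--Poincar\'e function
\cite[\S2]{Kot}. For a real place see \cite{CD}. The corresponding identity and
elliptic terms are also computed in \cite[\S2.4]{Kel}.

For $\gamma=\diag(x,1)$ put $\Delta(\gamma)=|1-x|\,|x|^{-1/2}$, and let
$\Phi_\rho(\gamma)$ be $\Delta(\gamma)$ times the character of $\rho'$ at $\gamma$.
This extends continuously to $x=1$. Subtracting a finite dimensional character
from an induced character gives
\begin{equation}\label{e:Steinberg}
\Phi_\rho(\gamma)=\frac{1+|x|-|1-x|}{|x|^{1/2}}\geq0\qquad\text{for trivial }\rho,
\end{equation}
and, at a real place,
\begin{equation}\label{e:discrete}
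\Phi_{\rho_m}(\gamma)=
\begin{cases}2\min(x,x^{-1})^{m-1/2}&x>0,\\0&x<0.\end{cases}
\end{equation}

\subsection{The function at $v_0$}
At $v_0$ we majorize the Steinberg representation instead of isolating it.

\begin{lem}\label{l:majorant}
There is a doubly positive function $f^+\geq0$ on $G'_{v_0}$ whose trace on the
Steinberg representation is at least $1$, and such that
\[
f^+(1)\leq C_0,\qquad\int f^+\leq C_0,
\]
with $C_0$ absolute. Its trace is nonzero on at most two characters of $G'_{v_0}$.
\end{lem}
\begin{proof}
If $v_0$ is real, fix a test function $\psi\geq0$ on $\PGL_2(\bbR)$ that does not
annihilate $D_2$, and take a suitable multiple of $\psi*\psi^*$. This group has
only two characters.

If $v_0$ is finite, with residue field of order $q$, let $I$ be the image of the
Iwahori subgroup and take $f^+=\one_I/\vol(I)$. The Steinberg representation has an
$I$-fixed vector, and only the two unramified characters are trivial on $I$. The
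formal degree of the Steinberg representation times the volume of
$\PGL_2(\calO_{F,v_0})$ is $(q-1)/2$. Therefore $f^+(1)=2(q+1)/(q-1)\leq6$.
\end{proof}

\subsection{Trace formula for $B'$}
Let $f=f_\rho\otimes f^1$ be a test function on $\calG'$, where $f^1$ is a function
of the components outside $v_1$. The trace formula reads
\begin{equation}\label{e:TF}
\sum_{\sigma}\tr\sigma(f)=hVf(1)+\sum_{\{\gamma\}}a(\gamma)O_\gamma(f)+P(f).
\end{equation}
On the left, $\sigma$ runs over the discrete spectrum of $B'^\times\bs\calG'$. On the
right, $\{\gamma\}$ runs over the conjugacy classes in $B'^\times/F^\times$ for which
$F(\gamma)$ is a quadratic field, and the $a(\gamma)$ are positive volumes. If $B'$
is a division algebra, then $P(f)=0$ and \eqref{e:TF} is the trace formula for a
compact quotient.

If $B'$ is the matrix algebra, let $M$ be the diagonal torus and let $f^1_M$ be the
constant term of $f^1$. Locally,
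\[
\varphi_M(\gamma)=|x|^{1/2}\iint\varphi(k^{-1}\gamma nk)\,dn\,dk,
\qquad\gamma=\diag(x,1),
\]
where $n$ runs over the upper unipotent group and $k$ over the maximal compact
subgroup. This is continuous in $\gamma$, and equals $\Delta(\gamma)O_\gamma(\varphi)$
for $x\neq1$. We then have, with a constant $a_M>0$ independent of $\rho$,
\begin{equation}\label{e:parabolic}
P(f)=-a_M\sum_{\gamma\in M(F)/F^\times}\Phi_\rho(\gamma)f^1_M(\gamma).
\end{equation}

Let us indicate how \eqref{e:TF} and \eqref{e:parabolic} are read off from Arthur's
invariant trace formula for $\GL_2$, integrated as usual over the central subgroup.
By (P1) and (P3), $f$ is cuspidal at $v_1$. Hence the spectral side reduces to its
discrete part \cite[II, Theorem 7.1]{Art88}, and the induced representations
occurring there have trace zero. Consider the geometric expansion
\cite[II, Theorem 3.3]{Art88}. The unipotent orbital integral vanishes, because at
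$v_1$ it is a multiple of $(f_\rho)_M(1)=0$. Since $(f_\rho)_M=0$, the splitting
formula \cite[I, Proposition 9.1]{Art88} reduces the terms attached to $M$ to a
positive multiple of $\sum_\gamma I_M(\gamma,f_\rho)f^1_M(\gamma)$. Finally, by
\cite[Theorem 5.1]{Art93} the invariant weighted orbital integral
$I_M(\gamma,f_\rho)$ is a fixed positive multiple of $-\Phi_\rho(\gamma)$ for regular
$\gamma$. The same holds at $\gamma=1$. Indeed, the value there is defined by a
limit, in which the correction term is a multiple of a split orbital integral of
$f_\rho$ and so vanishes.

\begin{rem}
For $F=\bbQ$ and $v_1=\infty$, the expression \eqref{e:parabolic} is the familiar
term $-\frac12\sum_{dd'=n}\min(d,d')^{2m-1}$ of the Eichler--Selberg formula. In the
setting of Theorem \ref{t:density}, $B'$ is a division algebra whenever
$[F:\bbQ]\geq a+2b+3$. So only the compact trace formula is needed in large degree.
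\end{rem}

\subsection{The sign of the geometric side}
Let $\phi$ be a doubly positive function on $G$. Put
$G_*=\prod_{v\in S\setminus\{v_1\}}G_v$, and regard $\phi$ as a function on
$G_*\times H$, constant on $H$ if $v_1\notin S$. Averaging $\phi$ under conjugation by
$H$ changes neither its traces, nor its orbital integrals, nor $\phi(1)$. We may
therefore write it as a finite sum
\[
\phi=\sum_\rho\phi_\rho\otimes\chi_\rho,
\]
with test functions $\phi_\rho$ on $G_*$. If $v_1\notin S$, and in particular if $v_1$
is finite, only the trivial $\rho$ occurs. For $\pi_*\in\widehat{G_*}$ we have
\begin{equation}\label{e:traces}
\tr\pi_*(\phi_\rho)=\tr(\pi_*\otimes\rho)(\phi)\geq0.
\end{equation}
Define a test function on $\calG'$ by
\begin{equation}\label{e:f}
f=\sum_\rho\phi_\rho\otimes f_\rho\otimes f^+\otimes\one\otimes\one_K,
\end{equation}
where $\one$ is the constant function on the factors $G_v$ with
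$v\in T\setminus(S\cup\{v_0,v_1\})$.

\begin{prop}\label{p:sign}
For this function, $\sum_\sigma\tr\sigma(f)\leq C_0\,hV\phi(1)$.
\end{prop}
\begin{proof}
By (P2), $f(1)=\phi(1)f^+(1)$. We have $\phi(1)\geq0$ by the Plancherel formula, so
the identity term in \eqref{e:TF} is at most $C_0hV\phi(1)$. We show that the other
terms are nonpositive.

Let $\gamma$ generate a quadratic field. It is then regular at every place. If it is
split at $v_1$, then $O_\gamma(f)=0$ by (P3). Otherwise let $\gamma_*$ be its image in
$G_*$, and let $\eta\in H$ correspond to its image in $H'$. By (P3),
\[
\sum_\rho O_{\gamma_*}(\phi_\rho)O_\gamma(f_\rho)
=-\sum_\rho O_{\gamma_*}(\phi_\rho)\chi_\rho(\eta)=-O_{(\gamma_*,\eta)}(\phi)\leq0.
\]
The remaining factors of $f$ are nonnegative functions, so $O_\gamma(f)\leq0$.

Now suppose that $B'$ is the matrix algebra. The constant terms of $f^+$ and
$\one_K$ are nonnegative. By \eqref{e:parabolic}, it remains to check that for every
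diagonal $\gamma$,
\begin{equation}\label{e:toshow}
\sum_\rho\Phi_\rho(\gamma)(\phi_\rho)_M(\gamma_*)\geq0.
\end{equation}
The function $w(\eta)=\sum_\rho(\phi_\rho)_M(\gamma_*)\chi_\rho(\eta)$ on $H$ is
nonnegative, being a limit of positive multiples of regular orbital integrals of
$\phi$. If only the trivial $\rho$ occurs, \eqref{e:toshow} follows from
\eqref{e:Steinberg}. Otherwise $v_1$ is real. For $0<y<1$,
\[
\sum_{m\geq1}y^{m-1/2}\chi_{\rho_m}(\theta)
=\frac{y^{1/2}(1+y)}{1-2y\cos\theta+y^2}>0.
\]
Integrating this against $w$ over $H$ gives
$\sum_my^{m-1/2}(\phi_{\rho_m})_M(\gamma_*)\geq0$. The sum is finite, so the
inequality persists at $y=1$. Together with \eqref{e:discrete}, this proves
\eqref{e:toshow}.
\end{proof}

\section{Main estimate}\label{s:main}
All our results follow from one inequality.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that for every admissible lattice
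$\Gamma\subset G$ and every doubly positive $\phi$,
\[
\sum_{\pi\in\widehat G}m(\pi,\Gamma)\tr\pi(\phi)
\leq C\Big(V\phi(1)+c(G)\int_G\phi\Big).
\]
\end{thm}

\subsection{Preliminary estimate}
Let $R(\phi)$ denote right convolution by $\phi$. The trace formula controls it on
all of $Y$, and the $h$ components of $Y$ need not be isospectral. The next lemma
shows that one component cannot carry much more than its share.

\begin{lem}\label{l:component}
For doubly positive $\phi$,
\[
\tr\big(R(\phi)\,|\,L^2(\Gamma\bs G)\big)\leq\frac4h\tr\big(R(\phi)\,|\,L^2(Y)\big).
\]
\end{lem}
\begin{proof}
Write $L^2(Y)=\bigoplus_\pi\calH_\pi$, where $\pi$ runs over the automorphic
representations of $\calG$. As a representation of $G$,
$\calH_\pi=\pi_S\otimes\bbC^{n(\pi)}$ with $n(\pi)$ finite. For a character $\chi$ of
$\calC$, let $M_\chi$ be multiplication by $\chi\circ\nu$. The projection onto
$L^2(\Gamma\bs G)$ is $\frac1h\sum_\chi M_\chi$.

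The operator $M_\chi$ is unitary and commutes with $G$. By multiplicity one it maps
$\calH_\pi$ onto $\calH_{\pi\otimes(\chi\circ\nu)}$. Hence $\calH_\pi$ contributes to the
trace of $R(\phi)M_\chi$ only if $\pi\otimes(\chi\circ\nu)\cong\pi$. In that case, by
Schur's lemma, $M_\chi$ acts on $\calH_\pi$ through a unitary matrix on
$\bbC^{n(\pi)}$. The contribution is then at most $n(\pi)\tr\pi_S(\phi)$ in absolute
value. For cuspidal $\pi$ this happens for at most four $\chi$, by (C). For a
character $\pi$ it happens only for trivial $\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
\begin{proof}
Let $f$ be as in \eqref{e:f}, and let $\sigma$ be a cuspidal representation of
$\calG'$. By (P1), $\tr\sigma(f)=0$ unless $\sigma_{v_1}=\rho'$ for one of the $\rho$ in
\eqref{e:f} and $\sigma_v$ is trivial for all $v\in T\setminus(S\cup\{v_0,v_1\})$. In
that case, with $\sigma_*$ the component on $G_*$,
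\[
\tr\sigma(f)=\tr\sigma_*(\phi_\rho)\cdot\tr\sigma_{v_0}(f^+)\cdot\dim(\sigma^T)^K\geq0,
\]
by \eqref{e:traces} and Lemma \ref{l:majorant}. Suppose that $\sigma=\pi'$, where
$\pi$ is cuspidal and $n(\pi)\neq0$. Then $\pi_v$ is trivial for all
$v\in T\setminus S$, so $\sigma_{v_0}$ is the Steinberg representation, and the same
formula gives $\tr\pi'(f)\geq n(\pi)\tr\pi_S(\phi)$. By (B) and Proposition
\ref{p:sign},
\begin{equation}\label{e:cusp}
\sum_{\pi\text{ cuspidal}}n(\pi)\tr\pi_S(\phi)
\leq C_0hV\phi(1)+\sum_\chi\big|\tr(\chi\circ\nu)(f)\big|,
\end{equation}
where the last sum is over the one dimensional automorphic representations of
$\calG'$.

By (P1), \eqref{e:char} and Lemma \ref{l:majorant}, each term of that sum is at most
$C_0\int\phi$. Suppose that the term of $\chi$ is nonzero, and consider $\chi\circ\nu$
as a character of $\calG$. It is trivial on $K$ and on $G_v$ for
$v\in T\setminus(S\cup\{v_0\})$, where for $v=v_1$ we use (P1). There are at most two
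possibilities for its restriction to $G_{v_0}$, and at most $c(G)$ for its
restriction to $G$. Two characters with the same restrictions differ by a character
of $\calC$. So the sum has at most $2c(G)h$ nonzero terms.

In the same way, $L^2(Y)$ contains at most $c(G)h$ one dimensional automorphic
representations, and each contributes at most $\int\phi$ to the trace. Adding them to
\eqref{e:cusp}, we get
\[
\tr\big(R(\phi)\,|\,L^2(Y)\big)\leq h\Big(C_0V\phi(1)+(2C_0+1)c(G)\int_G\phi\Big).
\]
Lemma \ref{l:component} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:moment}}
We prove it for any $G$ as in section \ref{s:background}.
\begin{proof}
Let $\psi\geq0$ be a test function. The kernel of $R(\psi)$ on $\Gamma\bs G$ is
$k_\psi(x,y)=\sum_{\gamma\in\Gamma}\psi(x^{-1}\gamma y)$. The square of its $L^2$ norm
is the trace of $R(\psi*\psi^*)$. Theorem \ref{t:main} gives
\[
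\iint k_\psi(x,y)^2\,dx\,dy\leq C\big(V\|\psi\|_2^2+c(G)\|\psi\|_1^2\big).
\]
Let $\psi$ tend to $\one_E$ in $L^1(G)\cap L^2(G)$. Then $k_\psi$ tends to $N_E$ in
$L^1$, and hence almost everywhere along a subsequence. The theorem follows from
Fatou's lemma.
\end{proof}

\section{Density estimates}\label{s:density}
\subsection{The unitary dual}\label{s:cells}
The tempered representations of $\PGL_2(\bbR)$ are the discrete series $D_{2m}$, the
spherical principal series $\pi_r$ of Laplace eigenvalue $\frac14+r^2$ with $r\geq0$,
and the twists $\pi_r\otimes\sgn$. The cells are the sets
\[
\{D_{2m}\}\quad(m\geq1),\qquad
\{\pi_r,\ \pi_r\otimes\sgn:n\leq r\leq n+1\}\quad(n=0,1,\ldots).
\]
Their Plancherel measures are $\asymp m$ and $\asymp1+n$. The tempered
representations of $\PGL_2(\bbC)$ are the principal series
$\pi_{k,r}\cong\pi_{-k,-r}$, induced from
$\diag(e^{u+i\theta},1)\mapsto e^{iru+ik\theta}$. The cells are the sets
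\[
\{\pi_{k,r}:n\leq r\leq n+1\}\qquad(k,n\in\bbZ),
\]
of Plancherel measure $\asymp1+k^2+n^2$. Here we write $\pi_r=\pi_{0,r}$.

Put $d=1$ in the real case and $d=2$ in the complex case. The non-tempered unitary
representations are the spherical representations $\pi_{it}$ with $0<t\leq d/2$,
together with their twists by $\sgn$ in the real case. The endpoint $t=d/2$ gives the
characters, and
\begin{equation}\label{e:p}
1-2/p(\pi_{it})=2t/d.
\end{equation}
We adjoin all of these to the cell with $n=0$ (and $k=0$), and call it the basic cell.
A cell of a product is a product of cells. We have
$p(\bigotimes_j\pi_j)=\max_jp(\pi_j)$.

\subsection{Doubly positive functions}
We recall how to construct test functions with prescribed traces. Below, $c$ denotes
positive constants depending only on the Haar measure.

In the real case, let $g\in C_c^\infty(\bbR)$ be even and put
$\hat g(r)=\int g(u)e^{iru}du$. Let $\phi_g$ be $1+\sgn$ times the spherical test
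function with Selberg transform $\hat g$. It has trace $\hat g(r)$ on $\pi_r$ and on
$\pi_r\otimes\sgn$, for real or imaginary $r$, and trace zero on the discrete series.
Moreover $\phi_g(1)=c\int\hat g(r)\,r\tanh(\pi r)\,dr$. Its orbital integral at
$\diag(x,1)$ is zero for $x<0$, and a positive multiple of $g(\log x)$ for $x>0$. At a
rotation by $\theta$ it is
\begin{equation}\label{e:elliptic}
c\int_0^\infty\frac{g(u)\cosh(u/2)}{\cosh u-\cos\theta}\,du.
\end{equation}
For these formulas see \cite[Chapter 10]{Iwa}.

In the complex case, let $g(u,\theta)=g(-u,-\theta)$ be smooth, compactly supported in
$u$, and a trigonometric polynomial in $\theta$. By the invariant Paley--Wiener theorem
\cite{CD}, there is a test function $\phi_g$ whose trace on the principal and
complementary series $\pi_{k,r}$ is
\[
\hat g(k,r)=\frac1{2\pi}\iint g(u,\theta)e^{iru+ik\theta}\,du\,d\theta.
\]
Its orbital integral at $\diag(e^{u+i\theta},1)$ is a positive multiple of
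$g(u,\theta)$. The Plancherel and Weyl integration formulas give
\[
\phi_g(1)=c\sum_k\int\hat g(k,r)(k^2+r^2)\,dr,\qquad
\int\phi_g=\frac1\pi\iint g\cdot(\cosh u-\cos\theta)\,du\,d\theta.
\]

In both cases, $g\geq0$ implies that the orbital integrals and the non-tempered traces
of $\phi_g$ are nonnegative. Thus $\phi_g$ is doubly positive as soon as $g\geq0$ and
$\hat g\geq0$ for real $r$.

\begin{lem}\label{l:test}
The following hold on each of $\PGL_2(\bbR)$ and $\PGL_2(\bbC)$.
\begin{enumerate}
\item For every cell $A$ there is a doubly positive $\phi_A$ with
$\tr\pi(\phi_A)\geq1$ for $\pi\in A$, $\phi_A(1)\ll\mu(A)$ and $\int\phi_A\ll1$.
\item For every $Q\geq1$ there is a doubly positive $\phi^Q$ with
$\tr\pi(\phi^Q)\geq Q^{1-2/p(\pi)}$ for non-tempered $\pi$, $\phi^Q(1)\ll1$ and
$\int\phi^Q\ll Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a smooth even $\beta\geq0$ of integral one, supported in $[-\frac12,\frac12]$, and
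put $\alpha=\beta*\beta$. Then $\hat\alpha\geq0$ on $\bbR$,
$\hat\alpha\geq\cos^2\frac12>\frac12$ on $[-1,1]$, and $\hat\alpha\geq1$ on $i\bbR$.

(1) For a principal series cell take $\phi_A=\phi_g$, where
\[
g=4\alpha(u)(1+\cos nu)\qquad\text{or}\qquad
g=4\alpha(u)\big(1+\cos(nu+k\theta)\big).
\]
In the real case $\hat g(r)=4\hat\alpha(r)+2\hat\alpha(r-n)+2\hat\alpha(r+n)$. In the
complex case the same three terms occur, at the angular frequencies $0$, $k$ and $-k$.
All the assertions follow from the formulas above and the rapid decay of $\hat\alpha$.

For $A=\{D_{2m}\}$ take $\phi_A=f_{\rho_m}+C_1\phi_0$, where $\phi_0$ is the function of
the basic cell. Since $\alpha(0)>0$, formula \eqref{e:elliptic} shows that the orbital
integral of $\phi_0$ at a rotation by $\theta\in(0,\pi]$ is $\gg1/\theta$. By (P3), that
of $f_{\rho_m}$ is at most $1/\sin(\theta/2)$ in absolute value. By (P1), the only
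negative traces of $f_{\rho_m}$ are on characters, and they equal $-1$. So $\phi_A$ is
doubly positive if $C_1$ is a large absolute constant. Finally $\phi_A(1)\ll m$ by (P2),
and $\int\phi_A\ll1$ by (P1).

(2) Put $L=1+\frac1d\log Q$, and take $\phi^Q=\phi_g$ with
$g=2\alpha*\one_{[-L,L]}*\one_{[-L,L]}$, independent of $\theta$. Then $g\geq0$ and
\[
\hat g(r)=8\hat\alpha(r)\frac{\sin^2(Lr)}{r^2}.
\]
The spherical Plancherel density is $O(r^2)$ in both cases, so
$\phi^Q(1)\ll\int\hat\alpha\ll1$. Also $\int\phi^Q=\hat g(id/2)\ll e^{dL}\ll Q$. For
$0<t\leq1$,
\[
\frac{2\sinh(Lt)}t\geq e^{Lt}\,\frac{1-e^{-2t}}t\geq(1-e^{-2})e^{Lt}.
\]
Hence $\hat g(it)\geq e^{2Lt}\geq Q^{2t/d}$, and we conclude by \eqref{e:p}.
\end{proof}

\subsection{Proof of Theorem \ref{t:density}}
\begin{proof}
Let $A=\prod_jA_j$ and $Q=\max(1,V\mu(A))$. The covolumes of arithmetic lattices in $G$
are bounded below \cite{Bor}, and so are the measures of the cells. Thus
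$Q\ll V\mu(A)$, with implied constants depending only on $a$ and $b$.

For $p=2$, apply Theorem \ref{t:main} to $\bigotimes_j\phi_{A_j}$. This gives
$\sum_{\pi\in A}m(\pi,\Gamma)\ll Q$.

For $p>2$, let $N_j$ be the total multiplicity of the $\pi\in A$ with $p(\pi_j)\geq p$.
It is enough to bound each $N_j$, and we may assume that $A_j$ is the basic cell. Apply
Theorem \ref{t:main} to the tensor product of $\phi^Q$ on the $j$th factor and
$\phi_{A_i}$ on the factors $i\neq j$. All traces are nonnegative, so Lemma
\ref{l:test} yields
\[
Q^{1-2/p}N_j\ll V\mu(A)+Q\ll Q.
\]
Therefore $N_j\ll Q^{2/p}$.
\end{proof}

\section{Some applications}\label{s:applications}
\subsection{The lattice point bound}
Let $G$ be $\PGL_2(\bbR)$ or $\PGL_2(\bbC)$, acting on $\bbH^{d+1}$ with base point $o$.
Let $\calM=\Gamma\bs\bbH^{d+1}$, and normalize the Haar measure so that
$V=\vol(\calM)$. The ball $\calB_t=\{g:\dist(o,go)\leq t\}$ has measure
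$\asymp e^{dt}$ for $t\geq1$.

\begin{cor}\label{c:count}
For admissible $\Gamma$ and $t\geq0$ we have, with an absolute implied constant,
\[
\frac1V\int_\calM\#\{\gamma\in\Gamma:\dist(x,\gamma x)\leq t\}\,dx
\ll e^{dt/2}+\frac{e^{dt}}V.
\]
\end{cor}
\begin{proof}
Take $E=\calB_{t/2+1}$. Unfolding gives
\[
\iint N_E(x,y)^2\,dx\,dy=\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma}\vol(xE\cap\gamma xE)\,dx.
\]
If $\dist(xo,\gamma xo)\leq t$, then the two balls contain the unit ball about the
midpoint of their centers, and the summand is $\gg1$. Now apply Theorem
\ref{t:moment}.
\end{proof}

\subsection{A covering lemma}
Theorem \ref{t:moment} shows that a set of measure $V$ contains a lattice point with
probability bounded below. A spectral gap raises this probability towards one, by the
usual variance argument (compare \cite{GK,PS}). Let $\Pi$ be the projection of
$L^2(\Gamma\bs G)$ onto the constants.

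\begin{lem}\label{l:cover}
Let $\Gamma\subset G$ be admissible. Let $\mathcal A$ be right convolution by a
probability measure supported in a compact set $D\subset G$, and suppose that
$\|\mathcal A-\Pi\|\leq\vartheta$. Let $E$ be compact, with $\lambda=\vol(E)/V>0$. Then
for $k\geq1$ the proportion of pairs $(x,y)$ with $N_{D^kE}(x,y)=0$ is
$\ll_G\vartheta^{2k}(1+\lambda^{-1})$.
\end{lem}
\begin{proof}
Put $\mathcal R=R(\one_E)/\vol(E)$. By Theorem \ref{t:moment}, the square of its
Hilbert--Schmidt norm is $\ll1+\lambda^{-1}$. We have
$\mathcal A^k\mathcal R-\Pi=(\mathcal A-\Pi)^k\mathcal R$, so the square of the
Hilbert--Schmidt norm of this operator is $\ll\vartheta^{2k}(1+\lambda^{-1})$. On the
other hand, its kernel equals $-1/V$ wherever $N_{D^kE}$ vanishes.
\end{proof}

The spectral gap comes from the theorem of Gelbart and Jacquet \cite{GJ}: every local
component of a unitary cuspidal representation of $\GL_2$ has exponent at most
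$\frac14$. By the Jacquet--Langlands correspondence, the same holds for $B$ at the split
places.

\subsection{Proof of Theorem \ref{t:distance}}
\begin{proof}
The probability that $\dist(x,y)<\frac1d\log V-u$ is $\ll e^{-du}$, by the volume of a
ball in $\bbH^{d+1}$.

For the other tail, let $\mathcal A$ be the average over $D=\calB_1$. It factors through
$L^2(\calM)$. By the Gelbart--Jacquet bound, every nonconstant eigenfunction has spectral
parameter $r$ with $|\mathrm{Im}\,r|\leq d/4$. Its eigenvalue under $\mathcal A$ is the
mean of the corresponding spherical function over the unit ball. In absolute value this
is at most the mean for $r=id/4$, which is an absolute constant $\vartheta<1$.

Apply Lemma \ref{l:cover} with $E=\calB_t$ and $t=\max(1,\frac1d\log V)$, so that
$\lambda\gg1$. Since $D^kE\subset\calB_{t+k}$, the probability that $\dist(x,y)>t+k$ is
$\ll\vartheta^{2k}$. Finally $t=\frac1d\log V+O(1)$, because $V$ is bounded below.
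\end{proof}

\subsection{Proof of Theorem \ref{t:gates}}
\begin{proof}
Here $S$ consists of $\fp$ and one real place. Let $K_\fp$ be the stabilizer of $o$ in
$\PGL_2(F_\fp)$, with measure one, and let $q+1$ be the valency of the tree. Let
$\calB_n\subset\PGL_2(F_\fp)$ be the ball of radius $n$. By transitivity,
$\Gamma\bs G/K_\fp=\Gamma_0\bs\PU(2)$. Hence $V=1/|\Gamma_0|$ and
$|\Gamma_n|=|\Gamma_0|\vol(\calB_n)\asymp q^n$.

Let $\Omega\subset\PU(2)$ be the ball of measure $\omega$ about the identity, and put
$E_n=\calB_n\times\Omega$. Then $\vol(E_n)/V=\omega|\Gamma_n|$. Since $\Omega$ is
invariant under conjugation, for $x,y\in\PU(2)$ we have
$N_{E_n}(x,y)=\#(\Gamma_n\cap\Omega xy^{-1})$. So the measure of the uncovered set is the
proportion of pairs at which $N_{E_n}$ vanishes.

Let $\mathcal A$ be the average over $D=\calB_1\times\{1\}$. It factors through
$L^2(\Gamma_0\bs\PU(2))$. One dimensional automorphic representations are trivial on
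$\PU(2)$, so they contribute only constants to this space. On the cuspidal part, the
Gelbart--Jacquet bound gives
\[
\|\mathcal A-\Pi\|\leq\vartheta=\frac{1+q^{1/4}+q^{3/4}}{q+2}<1.
\]
Let $t\geq0$ be least with $\omega|\Gamma_t|\geq1$. Then $\omega|\Gamma_t|\ll1$, and the
theorem is trivial for $n\leq t$. For $n>t$ we have $D^{n-t}E_t\subset E_n$, so Lemma
\ref{l:cover} bounds the measure of the uncovered set by $O(\vartheta^{2(n-t)})$. As
$\omega|\Gamma_n|\ll q^{n-t}$, the theorem holds with $\kappa=2\log(1/\vartheta)/\log q$.
\end{proof}

\end{document}
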